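\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{Assumption}{Assumption}
\newtheorem{propo}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{rmq}{Remark}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1:} }{\hfill\rule{0.5em}{0.5em}\medskip}
\newcommand{\T}{\mathbb{T}^d}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\ini}{{\rm in}}
\newcommand{\fin}{{\rm out}}

\title{\textbf{On the Multi-Dimensional Compressible Euler Equations\\ with Localized Controls}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Euler equations of an ideal gas on the torus of dimension $d\ge2$ are locally
exactly controllable near rest, by a force and a heat source supported in an arbitrary fixed open
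set. There is no geometric condition and no loss of derivatives, although the linearized system is in
general not even approximately controllable. We first establish an observability inequality along a
trajectory in which the gas drifts, so that in its own frame the control region moves, and carries a
temperature pattern which refracts every sound ray into that region. This gives exact
controllability near certain slow uniform flows. We then show that such a flow can be approached from
rest with any precision.
\end{abstract}

\noindent{\bf Keywords:} exact controllability, compressible Euler equations, moving controls, return
method, geometric control condition.

\section{Introduction}

We study whether a gas can be driven from one prescribed state to another by acting on a small part
of it. We begin with the model and its waves, because these show where the difficulties lie. Earlier
work is discussed at the end of the section.

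Let $d\ge2$, $\T=(\R/2\pi\Z)^d$ and $\gamma>1$. The state of an inviscid ideal gas is
$W=(\rho,u,p)$, where $\rho>0$ is the density, $u\in\R^d$ the velocity and $p>0$ the pressure. It obeys
\begin{equation}\label{euler}
\left\{\begin{array}{lcl}
\rho_t+\nabla\cdot(\rho u)=0&\mbox{in}&(0,T)\times\T,\\[1mm]
u_t+u\cdot\nabla u+\rho^{-1}\nabla p=f&\mbox{in}&(0,T)\times\T,\\[1mm]
p_t+u\cdot\nabla p+\gamma p\,\nabla\cdot u=q&\mbox{in}&(0,T)\times\T.
\end{array}\right.
\end{equation}
The controls are the body force $f$ and the heat source $q$. No mass is added or removed.

A gas carries three kinds of disturbances. {\it Sound} travels relative to the gas with speed
$c=(\gamma p/\rho)^{1/2}$, along rays which bend towards colder regions. {\it Vorticity} and
{\it entropy} are carried by the particles, and in a gas at rest they stay where they are.

We write $\|\cdot\|_s$ for the norm of $H^s=H^s(\T)$ and fix an integer $s>d/2+1$. Our main result is
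the following.

\begin{thm}\label{main}
Let $\omega\subset\T$ be any nonempty open set and let $\rho_*,p_*>0$. There exist $T>0$ and $\delta>0$
with the following property. If $W^\ini,W^\fin\in H^s$ satisfy
\[
\|W^\ini-(\rho_*,0,p_*)\|_s+\|W^\fin-(\rho_*,0,p_*)\|_s\le\delta,\qquad
\int_{\T}\rho^\ini\,dx=\int_{\T}\rho^\fin\,dx,
\]
then there are $f,q\in L^2(0,T;H^s)$, supported in $[0,T]\times\omega$, such that the solution of
\eqref{euler} with $W(0)=W^\ini$ exists in $C([0,T];H^s)$ and satisfies $W(T)=W^\fin$.
\end{thm}

The equality of the masses is necessary. If $\omega$ is not dense, $T$ cannot be arbitrarily small,
by finite speed of propagation. The heat source cannot be dropped, since for $q=0$ every particle keeps
its entropy $\log(p\rho^{-\gamma})$. For isentropic flows see Remark \ref{rem:isen}.

By scaling we assume from now on that $\rho_*=1$ and $p_*=1/\gamma$, so that $c=1$ at rest. For
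$V\in\R^d$ we set
\[
W_V:=(1,V,1/\gamma),\qquad D:=\partial_t+V\cdot\nabla .
\]
Linearizing \eqref{euler} at the uniform flow $W_V$ gives
\begin{equation}\label{flat}
D\rho'+\nabla\cdot u'=0,\qquad Du'+\nabla p'=f,\qquad Dp'+\nabla\cdot u'=q .
\end{equation}
For $V=0$, the quantities $\operatorname{curl}u'$ and $p'-\rho'$ are constant in time outside $\omega$.
Thus \eqref{flat} couples a wave equation to ordinary differential equations which the controls do not
reach, and it is not approximately controllable unless $\omega$ is dense.

The same obstruction occurs in the monodomain equations of cardiology. Kunisch and Souza \cite{KS},
building on \cite{MRR,CSRZ}, removed it by letting the control region pass over every point. We
use their idea, although our region $\omega$ is fixed: if the gas drifts with velocity $V$, then in the
frame of the gas the control region is $\omega-Vt$.

A second obstruction remains. If $\omega$ is small and $|V|<1$, some sound rays of \eqref{flat} are
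closed lines which avoid $\omega$. The moving region cures this too, because it can imprint any
temperature pattern on the passing gas, and such a pattern acts as a lens.

To be precise, let $B_R$ be the open ball of radius $R$ about the origin. After a translation we may
fix $r<\pi/5$ with $B_{5r}\subset\omega$. The {\it rays} of a smooth solution $\bar W$ of \eqref{euler}
are the integral curves $(x(t),\xi(t))$, $\xi\neq0$, of the Hamiltonians
\[
H_j(t,x,\xi)=\bar u(t,x)\cdot\xi+j\,\bar c(t,x)|\xi|,\qquad j\in\{-1,0,1\}.
\]
For $j=0$ they follow the particles. We shall construct a solution with the following property.

\begin{Assumption}\label{rays}
For every ray of $\bar W$ there is $t\in(0,T)$ such that $x(t)\in B_{4r}$.
\end{Assumption}

This solution starts and ends at a slow uniform flow $W_V$, and we deduce from it local exact
controllability near $W_V$. Theorem \ref{main} then follows once we show that $W_V$ can be approached
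from rest.

\begin{rmq}
This is an instance of Coron's return method \cite{Coron}. Only the data are small in Theorem \ref{main}.
On the way, the temperature of the gas changes by an amount which does not tend to zero with $\delta$.
\end{rmq}

Exact controllability of the incompressible Euler equations was proved by Coron \cite{Coron96} in two
dimensions and by Glass \cite{Glass00} in three. For compressible inviscid flows the exact results known
to us are one-dimensional. They concern classical solutions \cite{LR}, including the case of a vanishing
characteristic speed \cite{CGW}, and entropy solutions \cite{Glass07,Glass14}. In three dimensions,
Nersisyan \cite{Ner} proved approximate controllability, and exact controllability of finite-dimensional
projections, by a finite-dimensional force acting on the whole torus. For the viscous system, Ervedoza,
Glass and Guerrero \cite{EGG} obtained local exact controllability near constant states with nonzero
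velocity. To our knowledge, Theorem \ref{main} is the first exact controllability result for the
compressible Euler equations with localized controls in dimension $d\ge2$.

Compared with the problem in \cite{KS}, three new difficulties arise.
\begin{itemize}
\item Trapped rays. The propagating component is hyperbolic, so a geometric control condition is needed
\cite{BLR,LLTT}. We produce it by turning the weight of Fursikov and Imanuvilov \cite{FI} into a sound
speed. Glass \cite{Glass03} used a reference solution to deflect trapped trajectories in the
Vlasov--Poisson system.
\item Motion. In \cite{KS} the motion of the control region is given. Here it must be generated, and
Kelvin's theorem forces us to send vorticity across the torus, as in \cite{Coron96,Glass00}. The sound
emitted meanwhile must be removed before any lens is available.
\item Quasilinearity. The inverse mapping theorem would lose a derivative. We freeze the coefficients and
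prove observability uniformly with respect to them, as was done for water waves in \cite{ABH,Zhu}.
\end{itemize}

Section \ref{sec:prel} contains the weight, the choice of $V$ and the reference trajectory. Section
\ref{sec:unif} proves controllability near $W_V$. Section \ref{sec:rest} sets the gas in motion and
completes the proof of Theorem \ref{main}. Appendix \ref{app} treats the high frequencies in the
observability inequality.

\section{Preliminaries}\label{sec:prel}

We fix the following smooth functions:
\begin{itemize}
\item $\chi\in C_c^\infty(B_{3r};[0,1])$ with $\chi=1$ on $B_{2r}$, and
$\chi_1\in C_c^\infty(B_{5r};[0,1])$ with $\chi_1=1$ on $B_{4r}$;
\item $\kappa\in C_c^\infty(0,1)$ with $\kappa\ge0$ and $\int\kappa=1$;
\item a nondecreasing $\beta:\R\to[0,1]$, equal to $0$ on $(-\infty,1/4]$ and to $1$ on $[3/4,\infty)$.
\end{itemize}
We write $\Lambda=(1-\Delta)^{1/2}$, and $\langle\cdot,\cdot\rangle$ for the $L^2(\T)$ pairing.

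\subsection{Weight function and motion of the control region}

Take a Morse function on $\T$ and move its finitely many critical points into $B_r$ by a
diffeomorphism, as in \cite{FI}. After subtracting a constant we have a smooth $\psi\le0$ with
$\nabla\psi\ne0$ outside $B_r$. Fix $\lambda>0$ so large that
\begin{equation}\label{convex}
\lambda|\nabla\psi(x)|^2+\nabla^2\psi(x)(n,n)\ge1\qquad\forall x\notin B_r,\ \forall n\in\mathbb S^{d-1},
\end{equation}
and put $T_*:=2\|\nabla\psi\|_{L^\infty}+2\pi\sqrt d+1$.

\begin{lemma}\label{lens}
Let $c=e^{-\lambda\psi}$. Every integral curve of the Hamiltonian $\pm c(x)|\xi|$ meets $B_r$ in every time
interval of length $T_*$.
\end{lemma}
\begin{proof}
With $n=\pm\xi/|\xi|$ we have $\dot x=cn$ and $\dot n=\lambda c\,(\nabla\psi-(n\cdot\nabla\psi)n)$. Hence
\[
\frac d{dt}\big(e^{\lambda\psi}\,n\cdot\nabla\psi\big)=\lambda|\nabla\psi|^2+\nabla^2\psi(n,n).
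\]
The right-hand side is at least $1$ outside $B_r$, and
$|e^{\lambda\psi}n\cdot\nabla\psi|\le\|\nabla\psi\|_{L^\infty}$.
\end{proof}

For $V\in\R^d$ and $k\in\Z^d$ let $\sigma_k:=|k|+V\cdot k$. These are the acoustic frequencies of
\eqref{flat}.

\begin{lemma}\label{dioph}
There is $c_d>0$ such that every ball $\{|V|\le\delta\}$ contains a vector $V$ with rationally
independent components which satisfies
\begin{equation}\label{gap}
|\sigma_k-\sigma_l|\ge c_d\,(|k|+|l|)^{-2d-3}\qquad\mbox{for all }k,l\in\Z^d\mbox{ with }|k|\ne|l|.
\end{equation}
\end{lemma}
\begin{proof}
Let $c_d\le1/2$ and $n=|k|+|l|$. Since $|k|^2-|l|^2$ is a nonzero integer, $\big||k|-|l|\big|\ge1/n$. If
$\delta\le1/(2n^2)$, the inequality for the pair $(k,l)$ therefore holds in the whole ball. Otherwise it
fails only in a slab of width at most $2c_dn^{-2d-3}$, whose relative measure in the ball is at most
$Cc_dn^{-2d-3}/\delta\le2Cc_dn^{-2d-1}$. The sum over all pairs is less than $1$ if $c_d$ is small,
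independently of $\delta$. Rational independence holds almost everywhere.
\end{proof}

We call $V$ {\it admissible} if it is as in Lemma \ref{dioph} and $|V|\le r/T_*$. In particular $|V|<1/2$.
The lines with an admissible direction are equidistributed, so we can fix $T_V\ge T_*$ such that
\begin{equation}\label{sweep}
\int_0^{T_V}\chi(x+Vt)\,dt\ge1\qquad\forall x\in\T .
\end{equation}
Thus, in the frame of the gas, the control region passes over every point.

\subsection{Regular trajectories}

Write \eqref{euler} as $W_t+\sum_iA_i(W)\partial_iW=F$ with $F=(0,f,q)$. For $(\rho',u',p')$ and
$y=(y_1,y_2,y_3)$ in $\R\times\R^d\times\R$ define
\[
\mathcal T(W)(\rho',u',p')=\Big(\frac{p'}{\rho c},\,u',\,p'-c^2\rho'\Big),\qquad
K(\xi)y=(\xi\cdot y_2,\,y_1\xi,\,0).
\]
The matrix $K(\xi)$ is symmetric with eigenvalues $0,\pm|\xi|$, and a direct computation gives
\begin{equation}\label{sym}
\mathcal T(W)\Big(\sum_i\xi_iA_i(W)\Big)\mathcal T(W)^{-1}=(u\cdot\xi)I+cK(\xi).
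\end{equation}
So $\mathcal T^\top\mathcal T$ is a symmetrizer. We also use the isentropic system with a mass source $m$,
\begin{equation}\label{isen}
\rho_t+\nabla\cdot(\rho u)=m,\qquad u_t+u\cdot\nabla u+\nabla h(\rho)=f,\qquad
h(\rho)=\frac{\rho^{\gamma-1}-1}{\gamma-1}.
\end{equation}
It is symmetrizable too. If $m=0$, then $(\rho,u,\rho^\gamma/\gamma)$ solves \eqref{euler} with $q=0$.
The next lemma applies to both systems, with $F=(m,f)$ in the case of \eqref{isen}.

\begin{lemma}\label{stab}
Let $\ell>d/2+1$ be an integer. Let $\bar W$ be a solution on $[0,T]$ with source $\bar F$, with values
in a compact subset $\mathcal K$ of the state space, and such that
\[
\sup_t\|\bar W\|_{\ell+1}+\int_0^T\big(\|\nabla\bar W\|_\ell+\|\bar W_t\|_{L^\infty}\big)\,dt\le R.
\]
There is $C=C(\ell,\mathcal K,R)$ with the following property. If
\[
\mathsf e:=\|W(0)-\bar W(0)\|_\ell+\int_0^T\|F-\bar F\|_\ell\,dt\le\frac1{C(1+T)},
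\]
then the solution $W$ with source $F$ exists in $C([0,T];H^\ell)$ and
$\sup_t\|W-\bar W\|_\ell\le C\mathsf e$. Moreover, for each integer $k\ge\ell$ and each constant
$W_c\in\mathcal K$,
\begin{equation}\label{tame}
\sup_t\|W-W_c\|_k\le C(k,\mathcal K,R)\Big(\|W(0)-W_c\|_k+\int_0^T\|F\|_k\,dt\Big).
\end{equation}
\end{lemma}
\begin{proof}
We use the local existence theorem, the continuation principle and the Moser inequalities of
\cite[Chapter 2]{Majda}. The difference $w=W-\bar W$ solves
\[
w_t+\sum_iA_i(W)\partial_iw=F-\bar F-\sum_i\big(A_i(W)-A_i(\bar W)\big)\partial_i\bar W .
\]
While $\|w\|_\ell$ is below a small constant, its symmetrized energy $\mathcal E\simeq\|w\|_\ell^2$ satisfies
\[
\mathcal E'\le C\big(\|\nabla\bar W\|_\ell+\|\bar W_t\|_{L^\infty}+\|w\|_\ell+\|F-\bar F\|_\ell\big)\mathcal E
+C\|F-\bar F\|_\ell\,\mathcal E^{1/2}.
\]
As long as $\int_0^t\|w\|_\ell\le1$, Gronwall's lemma gives $\|w\|_\ell\le C\mathsf e$. The smallness of
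$(1+T)\mathsf e$ closes the continuity argument, and it bounds
$\int_0^T(\|\nabla W\|_{L^\infty}+\|W_t\|_{L^\infty})\,dt$. Finally, the energy
$\mathcal E_k\simeq\|W-W_c\|_k^2$ satisfies
$\mathcal E_k'\le C(\|\nabla W\|_{L^\infty}+\|W_t\|_{L^\infty})\mathcal E_k+C\|F\|_k\mathcal E_k^{1/2}$, which
gives \eqref{tame}.
\end{proof}

We now construct the reference trajectory. The gas is heated as it passes through the control region,
and later it is cooled again.

\begin{propo}\label{loop}
Let $V$ be admissible and $T=4T_V$. There is a smooth solution $\bar W$ of \eqref{euler} on $[0,T]$, with
controls supported in $B_{3r}$, which satisfies Assumption \ref{rays} and equals $W_V$ for $t\in[0,T_V]$
and for $t=T$.
\end{propo}
\begin{proof}
Let $\Theta_a(t,x)=\int_a^t\chi(x-V(t-t'))\,dt'$. Then $D\Theta_a=\chi$ and $\Theta_a\le0$ for $t\le a$.
By \eqref{sweep}, $\Theta_a\ge1$ for $t\ge a+T_V$. Put
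\[
\vartheta=\beta(\Theta_{T_V})-\beta(\Theta_{3T_V}),\qquad
\varrho=1-\vartheta\,\big(1-e^{2\lambda\psi(x-V(t-2T_V))}\big).
\]
The function $\vartheta$ takes values in $[0,1]$. It vanishes for $t\le T_V$ and near $t=T$, and it equals
$1$ for $t\in[2T_V,3T_V]$. Hence $0<\varrho\le1$, and $D\varrho$ is supported in $\operatorname{supp}\chi$.

The triple $(\varrho,V,1/\gamma)$ solves \eqref{euler}, except for the source $D\varrho$ in the mass equation.
We transfer this source to the other two equations. First we store the missing mass in the control region
by setting
\[
\bar\rho=\varrho+M(t)\chi,\qquad M(t)=\Big(\int_{\T}\chi\,dx\Big)^{-1}\int_{\T}(1-\varrho)\,dx\ge0 .
\]
Then $D\bar\rho$ has mean zero and is supported in $\operatorname{supp}\chi$. Bogovskii's operator on
$B_{3r}$ is a linear right inverse of the divergence which sends mean-zero test functions to test
functions \cite[Section III.3]{Galdi}. It gives a smooth $J$, supported in $B_{3r}$, with
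$\nabla\cdot J=D\bar\rho$, and $J$ vanishes for $t\le T_V$ and near $t=T$. Define
\[
\bar W=(\bar\rho,\ V-J/\bar\rho,\ 1/\gamma).
\]
The mass equation holds. The other two equations hold with $\bar f=\bar u_t+\bar u\cdot\nabla\bar u$ and
$\bar q=\nabla\cdot\bar u$, which are supported in $B_{3r}$.

It remains to check the rays. A ray with $j=0$ is a line of direction $V$ for $t\le T_V$, so it meets
$B_{3r}$ by \eqref{sweep}. Suppose that a ray with $j=\pm1$ avoids $B_{4r}$ for $t\in[2T_V,2T_V+T_*]$. Near
this part of the ray, $\bar u=V$ and $\bar c=e^{-\lambda\psi(X)}$, where $X=x-V(t-2T_V)$. Thus $(X,\xi)$ is a
curve as in Lemma \ref{lens}. Since $|V|T_*\le r$, it avoids $B_{3r}$, a contradiction.
\end{proof}

\section{Exact controllability near a slow uniform flow}\label{sec:unif}

In this section $V$ is admissible, and $T$ and $\bar W$ are given by Proposition \ref{loop}. Constants may
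depend on $V$.

\subsection{Controllability for the linear model}

For small $\delta>0$ let
\[
\mathcal Z_\delta=\big\{v:\ \sup_t\|v(t)\|_s+\|v_t\|_{L^2(0,T;H^{s-1})}\le\delta\big\}.
\]
This is a compact convex subset of $C([0,T];L^2)$. For $v\in\mathcal Z_\delta$ define
\[
L_vw=w_t+\sum_iA_i(\bar W+v)\partial_iw+\sum_i\int_0^1\big(A_i'(\bar W+\theta v)w\big)\partial_i\bar W\,d\theta .
\]
Then $\bar W+w$ solves the Euler system with source $\bar F+F$ if and only if $L_ww=F$. We consider
\begin{equation}\label{lin}
L_vw=\big(\mu\,\kappa(t/T_V)\chi,\ \chi_1f,\ \chi_1q\big),\qquad \mu\in\R,\quad f,q\in L^2(0,T;H^s).
\end{equation}
The scalar $\mu$ is an auxiliary control of the total mass. It will turn out to be zero.

Let $\mathcal T_v$, $u_v$ and $c_v$ denote $\mathcal T$, $u$ and $c$ evaluated at $\bar W+v$. By \eqref{sym},
the change of unknown $y=\mathcal T_v\Lambda^sw$ turns $L_vw=F$ into
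\begin{equation}\label{yeq}
y_t+P_vy+R_vy=\mathcal T_v\Lambda^sF,\qquad P_v=u_v\cdot\nabla+c_vK(\nabla).
\end{equation}
The operator $R_v$ collects the commutators with $\Lambda^s$, the zero order term of $L_v$, and
multiplications by first derivatives of $\mathcal T_v$. Hence $R_0(t)$ is a smooth family of classical
pseudodifferential operators of order $0$. Moreover,
\begin{equation}\label{small}
\|R_v-R_0\|_{L^2(0,T;\mathcal L(L^2))}+\sup_t\|(u_v-u_0,\,c_v-c_0)\|_{W^{1,\infty}}\le C\delta .
\end{equation}
Here we used that $H^s$ is an algebra, that $H^{s-1}\subset L^\infty$, and the Kato--Ponce inequality
$\|[\Lambda^s,a]\nabla w\|_0\le C\|a\|_s\|w\|_s$ \cite[Section 3.6]{Taylor}.

Since $P_v^*=-P_v-S_v$ with $S_v=(\nabla\cdot u_v)I+K(\nabla c_v)$, the adjoint system is
\begin{equation}\label{adj}
z_t+P_vz=Q_vz,\qquad Q_v=R_v^*-S_v .
\end{equation}
Both \eqref{yeq} and \eqref{adj} are symmetric hyperbolic with coefficients that are Lipschitz in $x$. They
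are well posed in $L^2$, forward and backward in time, uniformly for $v\in\mathcal Z_\delta$.

\subsubsection{Observability inequality}

To a solution $z$ of \eqref{adj} we associate $\zeta=(\zeta_\rho,\zeta_u,\zeta_p):=\Lambda^s\mathcal T_v^\top z$.
For $v=0$, the $u$- and $p$-components of $\mathcal T_0^\top z$ form the vector
\[
Ez:=\Big(z_2,\ \frac{z_1}{\bar\rho\,\bar c}+z_3\Big).
\]
The matrix $E$ is injective on each eigenspace of $K(\xi)$. Indeed, the eigenspaces for $\pm|\xi|$ are
spanned by $(1,\pm\xi/|\xi|,0)$, and $z_1=0$ on the kernel. Together with Assumption \ref{rays}, this gives
the following lemma, which is proved in Appendix \ref{app}.

\begin{lemma}\label{high}
Let $v_n\in\mathcal Z_{\delta_n}$ with $\delta_n\to0$. Let $z_n$ solve \eqref{adj} with $v=v_n$ and be bounded
in $C([0,T];L^2)$. If $z_n\to0$ in $C([0,T];H^{-1})$ and $\chi_1Ez_n\to0$ in $L^2((0,T)\times\T)$, then
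$z_n\to0$ in $L^2_{\rm loc}((0,T);L^2)$.
\end{lemma}

\begin{thm}\label{obs}
There are $\delta_0,C>0$ such that, for all $v\in\mathcal Z_{\delta_0}$, every $L^2$ solution of \eqref{adj}
satisfies
\[
\|z(T)\|_0\le C\Big(\Big|\int_0^T\kappa(t/T_V)\langle\zeta_\rho,\chi\rangle\,dt\Big|
+\|\chi_1(\zeta_u,\zeta_p)\|_{L^2(0,T;H^{-s})}\Big).
\]
\end{thm}
\begin{proof}
Otherwise there are $v_n\in\mathcal Z_{\delta_n}$, $\delta_n\to0$, and solutions $z_n$ with
$\|z_n(T)\|_0=1$ for which the right-hand side tends to zero. The norms $\|z_n(t)\|_0$ are bounded above and
below by positive constants, and $\partial_tz_n$ is bounded in $L^2(0,T;H^{-1})$. So a subsequence converges in
$C([0,T];H^{-1})$ to some $z$. By \eqref{small}, $z$ solves \eqref{adj} with $v=0$. The associated $\zeta$
solves $L_0^*\zeta=0$, and
\begin{equation}\label{zero}
\zeta_u=0,\quad\zeta_p=0\quad\mbox{in }(0,T)\times B_{4r},\qquad
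\int_0^T\kappa(t/T_V)\langle\zeta_\rho,\chi\rangle\,dt=0 .
\end{equation}

We claim that $z=0$. On $(0,T_V)$ we have $\bar W=W_V$, so $\zeta$ solves the adjoint of \eqref{flat}:
\[
D\zeta_\rho=0,\qquad D\zeta_u+\nabla(\zeta_\rho+\zeta_p)=0,\qquad D\zeta_p+\nabla\cdot\zeta_u=0 .
\]
The first two equations show that $\zeta_\rho$ is constant in $(0,T_V)\times B_{4r}$. This constant is zero by
\eqref{zero}. Since $D\zeta_\rho=0$, \eqref{sweep} gives $\zeta_\rho=0$ in $(0,T_V)\times\T$.

It follows that $\zeta_p(t,x+Vt)$ solves the wave equation with speed $1$. It vanishes in
$(0,T_*)\times B_r$, and $T_*$ exceeds twice the diameter of $\T$. By the global form of Holmgren's theorem
\cite[Section 8.6]{Hor}, it vanishes near $\{T_*/2\}\times\T$, and hence in $(0,T_V)\times\T$. Then
$D\zeta_u=0$, and $\zeta_u=0$ by \eqref{sweep} again. Thus $z=0$ on $(0,T_V)$, and on $[0,T]$ by uniqueness.

Now $\Lambda^{-s}\chi_1\Lambda^s-\chi_1$ has order $-1$, $z_n\to0$ in $C([0,T];H^{-1})$, and
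$\mathcal T_{v_n}\to\mathcal T_0$ uniformly. The convergence of $\chi_1(\zeta_{n,u},\zeta_{n,p})$ to zero
therefore gives $\chi_1Ez_n\to0$ in $L^2$. Lemma \ref{high} contradicts the lower bound for $\|z_n(t)\|_0$.
\end{proof}

\subsubsection{Exact controllability}

\begin{propo}\label{lincontrol}
There is $C_1>0$ such that for all $v\in\mathcal Z_{\delta_0}$ and $w^\ini,w^\fin\in H^s$, system \eqref{lin} has
a solution $w\in C([0,T];H^s)$ with $w(0)=w^\ini$, $w(T)=w^\fin$ and
\begin{equation}\label{cost}
|\mu|+\|(f,q)\|_{L^2(0,T;H^s)}+\sup_t\|w\|_s+\|w_t\|_{L^2(0,T;H^{s-1})}\le C_1\big(\|w^\ini\|_s+\|w^\fin\|_s\big).
\end{equation}
\end{propo}
\begin{proof}
If $y(0)=0$, then \eqref{yeq} and \eqref{adj} give $\langle y(T),z(T)\rangle=\int_0^T\langle F,\zeta\rangle\,dt$.
Theorem \ref{obs} thus says that the adjoint of the map $(\mu,f,q)\mapsto y(T)\in L^2$ is bounded below,
uniformly in $v$. So this map has a uniformly bounded right inverse. Apply it to the difference between the
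target and the free evolution of the initial datum. The energy estimate for \eqref{yeq} and equation
\eqref{lin} give the bounds on $w$ and $w_t$.
\end{proof}

\subsection{Controllability for the nonlinear model}

\begin{propo}\label{local}
For each admissible $V$ there is $\delta_V>0$ with the following property. Any two states of equal mass, at
$H^s$-distance at most $\delta_V$ from $W_V$, are joined in time $4T_V$ by a solution of \eqref{euler} in
$C([0,4T_V];H^s)$, with controls in $L^2(0,4T_V;H^s)$ supported in $B_{5r}$.
\end{propo}
\begin{proof}
Let $\delta_V=\delta_0/(2C_1)$ and write the two states as $W_V+w^\ini$ and $W_V+w^\fin$. For
$v\in\mathcal Z_{\delta_0}$, let $\Phi(v)$ be the set of all $w$ which solve \eqref{lin} for some $(\mu,f,q)$,
take these end values and satisfy \eqref{cost}. It is a nonempty convex subset of $\mathcal Z_{\delta_0}$.

The graph of $\Phi$ is closed in $C([0,T];L^2)^2$. Indeed, convergent sequences in $\mathcal Z_{\delta_0}$ converge
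in $C([0,T];H^{s-1})$ by interpolation, and the controls converge weakly along a subsequence, so we can
pass to the limit in \eqref{lin} and \eqref{cost}. The Kakutani--Fan--Glicksberg theorem gives $w\in\Phi(w)$.

Then $W=\bar W+w$ joins the two states. It solves \eqref{euler} with the controls $\bar f+\chi_1f$ and
$\bar q+\chi_1q$, and with the source $\mu\kappa(t/T_V)\chi$ in the mass equation. Integrating that equation
over $(0,T)\times\T$ and using the equality of the masses, we find $\mu=0$.
\end{proof}

\section{Exact controllability near the rest state}\label{sec:rest}

We have no lower bound for $\delta_V$, so we must approach a fixed $W_V$ with arbitrary precision. This is
done within the isentropic system \eqref{isen}. We call $(\rho,u)$ a {\it potential state with mean velocity}
$V$ if
\[
(\rho,u)=(1,V)+w,\qquad w=(a,\nabla\phi),\qquad\int_{\T}a\,dx=0,
\]
with $\phi$ periodic. This class is preserved by \eqref{isen} when $m=0$ and $f$ is a periodic gradient.

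\subsection{Creating the drift}

The following lemma is a variant of the construction in \cite{Coron96,Glass00}.

\begin{lemma}\label{flush}
There is $J\in C_c^\infty((0,1)\times B_{r/2};\R^d)$ such that, for $\phi=\Delta^{-1}\nabla\cdot J$, every
trajectory of $\nabla\phi$ enters $B_r$ during $[0,1]$.
\end{lemma}
\begin{proof}
Fix $x\notin B_r$. We claim that the vectors $\nabla\Delta^{-1}\nabla\cdot J(x)$, for
$J\in C_c^\infty(B_{r/2};\R^d)$, span $\R^d$. Suppose that they are all orthogonal to $n\neq0$, and let $\Gamma$
be the Green function of $\T$. Then $\nabla(n\cdot\nabla\Gamma)$ vanishes on an open set. By analyticity it
vanishes on the connected set $\T\setminus\{0\}$. This is impossible, since $n\cdot\nabla\Gamma$ is unbounded
near $0$.

By compactness, finitely many such fields $\nabla\phi_i$ span $\R^d$ at every point of a neighbourhood of
$\T\setminus B_r$. Join $x$ to a point of $B_r$ by a smooth path $x(\tau)$ in this neighbourhood, constant near
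its ends. Write $\dot x(\tau)=\sum_ia_i(\tau)\nabla\phi_i(x(\tau))$ with $a_i$ smooth and compactly supported.
The flow of $\sum_ia_i\nabla\phi_i$ takes a neighbourhood of $x$ into $B_r$, and running it backwards returns
every point to its place. Finitely many of these neighbourhoods cover $\T\setminus B_r$. Concatenate the
corresponding round trips and rescale time.
\end{proof}

\begin{propo}\label{drift}
Let $\ell\ge s+2$ be an integer. There are $C,\eps_0>0$ such that the following holds for $0<\eps\le\eps_0$
and $|V|\le\eps^2$. System \eqref{isen} with $m=0$ has a solution in $C([0,1/\eps];H^\ell)$, with force in
$L^\infty(0,1/\eps;H^{\ell-1})$ supported in $B_{5r}$, which leads from $(1,0)$ to a potential state $(1,V)+w$
with $\|w\|_\ell\le C\eps^2$.
\end{propo}
\begin{proof}
Let $T=1/\eps$. All constants below are independent of $\eps$ and $V$.

{\it Step 1: a slow approximate solution.} With $\phi(\tau,x)$ and $J(\tau,x)$ from Lemma \ref{flush}, define
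\[
\bar u=\eps\nabla\phi(\eps t,x),\qquad
h(\bar\rho)=-\eps^2\big(\phi_\tau+\tfrac12|\nabla\phi|^2\big)(\eps t,x),\qquad
m=\eps\,\nabla\cdot J(\eps t,x).
\]
The pair $(\bar\rho,\bar u)$ equals $(1,0)$ at $t=0$ and $t=T$. It solves \eqref{isen} with zero force and with
mass source $m+O(\eps^3)$, in every Sobolev norm. It satisfies the hypothesis of Lemma \ref{stab} with $R$
independent of $\eps$. Let
\[
\mathcal V=\{v\in C([0,T];L^2):\ \sup_t\|v-\bar u\|_\ell\le\eps^{3/2}\}.
\]
For $v\in\mathcal V$ we have $\int_0^T\|v\|_\ell\,dt\le C$, and the flows of $v$ and $\bar u$ differ by
$O(\eps^{1/2})$. Every trajectory of $\bar u$ enters $B_r$, and $|\bar u|\le C\eps$. Hence, for some $\tau_0>0$
and all small $\eps$, every trajectory of $v$ spends a time at least $\tau_0/\eps$ in $B_{2r}$.

{\it Step 2: the force.} Given $v\in\mathcal V$, solve
\[
\Theta_t+v\cdot\nabla\Theta=\frac\eps{\tau_0}\chi,\qquad Y_t+v\cdot\nabla Y=-V\cdot v,\qquad\Theta(0)=Y(0)=0.
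\]
Then $\|\Theta\|_\ell\le C$, $\|Y\|_\ell\le C|V|$ and $\Theta(T)\ge1$. Put
\[
b=\frac\eps{\tau_0}\chi\,\beta'(\Theta),\qquad f^0=b\,(V+\nabla Y),\qquad g=\Delta^{-1}\nabla\cdot f^0 .
\]
Both $f^0$ and $\operatorname{curl}f^0=\nabla b\wedge(V+\nabla Y)$ are $O(\eps|V|)$ in $H^{\ell-1}$. Therefore $g$
and the divergence-free field $f^0-\nabla g$ are $O(\eps|V|)$ in $H^\ell$. Since $\chi_1f^0=f^0$, the force
\[
f:=f^0-\nabla(\chi_1g)=\chi_1(f^0-\nabla g)-g\nabla\chi_1
\]
is supported in $B_{5r}$ and satisfies $\sup_t\|f\|_\ell\le C\eps|V|$.

{\it Step 3: a fixed point.} Let $(\rho,u)$ solve \eqref{isen} from rest with the sources $m$ and $f$. Lemma
\ref{stab} applies with $\mathsf e\le C\eps^2$ and gives
\begin{equation}\label{close}
\sup_t\|(\rho,u)-(\bar\rho,\bar u)\|_\ell\le C\eps^2 .
\end{equation}
So $v\mapsto u$ maps the closed convex set $\mathcal V$ into itself when $\eps$ is small. Its image is
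relatively compact in $C([0,T];L^2)$, because $u_t$ is bounded in $L^\infty(0,T;H^{\ell-1})$. The map is
continuous in that space: the $L^2$ estimate for transport equations and interpolation give the continuity of
$(\Theta,Y)$ in $C([0,T];H^{\ell-1})$, hence of $f$ in $C([0,T];L^2)$, and the $L^2$ estimate for \eqref{isen}
gives that of $u$. By Schauder's theorem we may take $v=u$.

{\it Step 4: the final state.} For a vector field $\alpha$ let
$\mathcal D\alpha=\alpha_t+u\cdot\nabla\alpha+\sum_i\alpha_i\nabla u_i$. Then
$\mathcal D\nabla\Psi=\nabla(\Psi_t+u\cdot\nabla\Psi)$ for every function $\Psi$, and $\mathcal DV=\nabla(V\cdot u)$.
So $\mathcal D(V+\nabla Y)=0$, and $\alpha:=\beta(\Theta)(V+\nabla Y)$ satisfies $\mathcal D\alpha=f^0$. The
momentum equation now reads
\[
\mathcal D(u-\alpha)=\nabla\big(\tfrac12|u|^2-h(\rho)-\chi_1g\big),\qquad(u-\alpha)(0)=0 .
\]
Let $\Psi$ solve $\Psi_t+u\cdot\nabla\Psi=\frac12|u|^2-h(\rho)-\chi_1g$ with $\Psi(0)=0$. By uniqueness
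$u-\alpha=\nabla\Psi$, which is Weber's classical formula. Since $\beta(\Theta(T))=1$, we obtain
$u(T)=V+\nabla(Y+\Psi)(T)$. The mass is unchanged because $m$ has mean zero. Thus the final state is potential
with mean velocity $V$, and \eqref{close} gives the bound on $w$.

{\it Step 5: removal of the mass source.} Replace $u$ by $\tilde u=u-\eps J(\eps t,x)/\rho$. The end states
do not change, and $\rho_t+\nabla\cdot(\rho\tilde u)=0$. The new force
$\tilde u_t+\tilde u\cdot\nabla\tilde u+\nabla h(\rho)$ belongs to $L^\infty(0,T;H^{\ell-1})$ and equals $f$
outside $B_{r/2}$.
\end{proof}

\subsection{Removing the sound}

The remainder $w$ in Proposition \ref{drift} is a sound wave, and it need not be small compared with $V$. We
therefore need to damp it with a smallness condition that does not depend on $V$.

We use the following fact: there is $c_0>0$ such that
\begin{equation}\label{eig}
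\int_{\T}\chi|\varphi|^2\,dx\ge c_0\|\varphi\|_0^2\qquad\mbox{for every eigenfunction $\varphi$ of $\Delta$ on $\T$.}
\end{equation}
It follows by applying to $\varphi$ the observability inequality for the Schr\"odinger equation on $\T$,
which holds for every nonempty open set. This inequality is due to Jaffard \cite{Jaffard}; for all $d$ see
\cite[Theorem 4]{AM}.

For $w=(a,\nabla\phi)$ and a force $\nabla g$, the linearization of \eqref{isen} at $(1,V)$ is
\begin{equation}\label{acou}
Da+\Delta\phi=0,\qquad D\nabla\phi+\nabla a=\nabla g .
\end{equation}

\begin{lemma}\label{low}
Let $V$ be admissible, $N\ge1$ and $T=N^{2d+4}$. Let $w^0=(a^0,\nabla\phi^0)$ have its Fourier modes in
$\{0<|k|\le N\}$. There is a real $g\in C_c^\infty((0,T)\times B_{3r})$ such that the solution of \eqref{acou}
with $w(0)=w^0$ satisfies, for all $\ell,M\ge0$,
\[
\sup_t\|w\|_\ell+\int_0^T\|\nabla g\|_\ell\,dt\le C_\ell\|w^0\|_\ell,\qquad
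\|w(T)\|_\ell\le C_{\ell,M}N^{-M}\|w^0\|_0 .
\]
The constants do not depend on $V$ or $N$.
\end{lemma}
\begin{proof}
Normalize $\phi$ to have mean zero and set $Z=\phi-i(-\Delta)^{-1/2}a$. Then $\|Z\|_{\ell+1}\simeq\|w\|_\ell$.
On the nonzero modes, \eqref{acou} becomes $Z_t+iHZ=g$, where $H$ is the Fourier multiplier with symbol
$\sigma_k$. Let $\pi_n$ be the projection on the modes with $|k|^2=n$, and let
\[
\mathcal G=\frac1T\int_0^T\kappa(t/T)\,e^{itH}\chi\,e^{-itH}\,dt .
\]
The unitary group $e^{-itH}$ preserves the range of $\pi_n$. By \eqref{eig}, the operator
$\mathcal G_n=\pi_n\mathcal G\pi_n$ satisfies $\mathcal G_n\ge c_0$ on that range. Define
\[
X=\sum_{1\le n\le N^2}\mathcal G_n^{-1}\pi_nZ(0),\qquad
g=-\frac2T\,\kappa(t/T)\,\chi\operatorname{Re}\big(e^{-itH}X\big).
\]
We have $\|X\|_{\ell+1}\le c_0^{-1}\|Z(0)\|_{\ell+1}$, and the first estimate follows from Duhamel's formula.

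Let $\tilde\kappa(\tau)=\int\kappa(t)e^{i\tau t}dt$. For $k\ne0$, the $k$th Fourier coefficient of $e^{iTH}Z(T)$ is
\[
\hat Z_k(0)-\sum_{0<|l|\le N}\hat\chi_{k-l}\,\tilde\kappa\big(T(\sigma_k-\sigma_l)\big)\hat X_l
-\sum_{0<|l|\le N}\hat\chi_{k+l}\,\tilde\kappa\big(T(\sigma_k+\sigma_l)\big)\overline{\hat X_l}.
\]
By the choice of $X$, the terms of the first sum with $|l|=|k|$ cancel $\hat Z_k(0)$. Consider the remaining
terms. If $|k|\le2N$, the argument of $\tilde\kappa$ has modulus at least a constant times $N$, by \eqref{gap}
and because $\sigma_k+\sigma_l\ge1$. If $|k|>2N$, then $|k\pm l|\ge|k|/2$. Since $\tilde\kappa$ and $\hat\chi$
decay rapidly, each remaining term is at most $C_{M'}(N+|k|)^{-M'}|\hat X_l|$ for every $M'$. Summation gives the
second estimate.
\end{proof}

We now control higher and higher frequencies on successive time intervals, in the spirit of Lebeau and
Robbiano \cite{LeRo}. Regularity takes the place of parabolic dissipation.

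\begin{propo}\label{damp}
Let $M=4d+14$ and $s_1=s+2M$. There is $\delta_1>0$ with the following property. Let $V$ be admissible, let
$(1,V)+w_0$ be a potential state with $\|w_0\|_{s_1}\le\delta_1$, and let $\eta>0$. Then a smooth force supported
in $B_{3r}$ steers \eqref{isen}, with $m=0$, from this state to within $\eta$ of $(1,V)$ in $H^s$. This takes a
finite time, and the solution is continuous with values in $H^{s_1}$.
\end{propo}
\begin{proof}
Let $N_0$ be large, $N_{n+1}=N_n^{3/2}$ and $\delta_1=N_0^{-M}$. We show by induction that one can reach potential
states $(1,V)+w_n$ with
\begin{equation}\label{ind}
\|w_n\|_s\le N_n^{-M},\qquad\|w_n\|_{s_1}\le N_n .
\end{equation}
This holds for $n=0$. Assume it for some $n$, and write $N=N_n$ and $T=N^{2d+4}$. Apply Lemma \ref{low} to the
projection of $w_n$ on the modes $|k|\le N$. Call the resulting linear solution $w$ and the force $\nabla g$. Then
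\[
\sup_t\|w\|_{s+1}+\int_0^T\|\nabla g\|_{s+1}\,dt\le CN^{1-M},\qquad\|w(T)\|_s\le CN^{-2M}.
\]
The function $(1,V)+w$ solves \eqref{isen} with the source $(0,\nabla g)$, up to an error bounded in $H^s$ by
$C\|w\|_{s+1}^2$. Since $TN^{1-M}\le1$, it satisfies the hypothesis of Lemma \ref{stab} for $\ell=s$, with $R$
independent of $n$ and $V$.

Compare it with the solution of \eqref{isen} which starts from $(1,V)+w_n$ and has the force $\nabla g$. We have
\[
\mathsf e\le N^{-2M}\|w_n\|_{s_1}+CTN^{2-2M}\le CN^{2d+6-2M}=CN^{-3M/2-1},
\]
so $(1+T)\mathsf e$ is small. Hence that solution exists on $[0,T]$ and ends at a potential state
$(1,V)+w_{n+1}$. By Lemma \ref{stab} and Lemma \ref{low},
\[
\|w_{n+1}\|_s\le C\mathsf e+CN^{-2M}\le N^{-3M/2},\qquad
\|w_{n+1}\|_{s_1}\le C\Big(\|w_n\|_{s_1}+\int_0^T\|\nabla g\|_{s_1}dt\Big)\le CN\le N^{3/2},
\]
provided that $N_0$ is large. The choice of $N_0$ does not depend on $V$. This proves \eqref{ind}, and we stop
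as soon as $N_n^{-M}\le\eta$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Apply Proposition \ref{drift} with $\ell=s_1$, and fix $\eps\le\eps_0$ with $C\eps^2\le\delta_1$ and
$\eps^2\le r/T_*$. By Lemma \ref{dioph} there is an admissible $V$ with $|V|\le\eps^2$. Let $\delta_V$ be given by
Proposition \ref{local}.

Follow the solution of Proposition \ref{drift} by that of Proposition \ref{damp}, with $\eta$ small enough, and set
$p=\rho^\gamma/\gamma$. We obtain a solution of \eqref{euler} on some interval $[0,T_1]$, which starts from the
rest state $W_0$ and ends within $\delta_V/2$ of $W_V$ in $H^s$. This solution and its controls are bounded in
$H^{s+1}$, and the controls are supported in $B_{5r}$.

By Lemma \ref{stab} for system \eqref{euler}, there is $\delta>0$ such that the same controls take every state
within $\delta$ of $W_0$ to a state within $\delta_V$ of $W_V$. Apply them to $W^\ini(x)$ and to $W^\fin(-x)$. Call
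the two solutions $W^1$ and $W^2$.

If $W$ solves \eqref{euler} with controls $(f,q)$, then $W(T_1-t,-x)$ solves it with controls $-(f,q)(T_1-t,-x)$.
The ball $B_{5r}$ and the state $W_V$ are invariant under this symmetry. So $W^2(T_1-t,-x)$ is a controlled solution
which leads from $W^2(T_1,-x)$ to $W^\fin$. The states $W^1(T_1,x)$ and $W^2(T_1,-x)$ have the same mass and lie within
$\delta_V$ of $W_V$, so Proposition \ref{local} joins them. The concatenation of the three pieces leads from $W^\ini$ to
$W^\fin$ in the time $T=2T_1+4T_V$. \hfill\rule{0.5em}{0.5em}

\begin{rmq}\label{rem:isen}
The heat source was used for the entropy and for the lens. Suppose that every straight line of $\T$ meets
$\omega$. Then Theorem \ref{main} also holds for the isentropic system \eqref{isen} with $m=0$, with the force as
the only control. For $\gamma=d=2$ these are the shallow water equations.

Indeed, Section \ref{sec:rest} is already isentropic. By compactness there are an open set $\omega'\Subset\omega$ and
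$T_0>0$ such that, for all small $V$, every line with velocity in $V+\mathbb S^{d-1}$ meets $\omega'$ within time
$T_0$. In Section \ref{sec:unif}, take $\bar W\equiv(1,V)$ and $T=\max(T_0,T_V)+1$, replace $B_{4r}$ by
$B_{4r}\cup\omega'$ in Assumption \ref{rays}, and choose $\chi_1\in C_c^\infty(\omega)$ equal to $1$ on that set. The
component $y_3$ disappears, $\mathcal T(\rho',u')=(c\rho'/\rho,u')$, and $Ez=z_2$ is still injective on the eigenspaces
of $K(\xi)$. In the proof of Theorem \ref{obs} the limit solves $D\zeta_\rho+\nabla\cdot\zeta_u=0$ and
$D\zeta_u+\nabla\zeta_\rho=0$. As before, $\zeta_\rho=0$ in $(0,T_V)\times B_{4r}$. Holmgren's theorem gives $\zeta_\rho=0$
everywhere, and \eqref{sweep} gives $\zeta_u=0$. The rest is unchanged.

We do not know whether the condition on $\omega$ can be removed for the isentropic system.
\end{rmq}

\appendix
\section{High frequencies of the adjoint system}\label{app}

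We prove Lemma \ref{high} with microlocal defect measures \cite{Gerard}. Let $b(t,x,\xi)$ be a smooth matrix
symbol for $\xi\neq0$, homogeneous in $\xi$ and compactly supported in $t\in(0,T)$. Set
$\Op(b)z=\sum_{k\ne0}b(t,x,k)\hat z_ke^{ik\cdot x}$.

Since $z_n\to0$ in $C([0,T];H^{-1})$, operators of order $-1$ contribute nothing to the limits below. By
G\aa rding's inequality, with $t$ as a parameter, we can pass to a subsequence and find a nonnegative Hermitian
matrix-valued measure $\nu$ on $(0,T)\times\T\times\mathbb S^{d-1}$ such that
\[
\int_0^T\langle\Op(b)z_n,z_n\rangle\,dt\longrightarrow\int\tr(b\,d\nu)
\]
for all $b$ of degree $0$. It suffices to show that any such $\nu$ is zero.

Let $\Pi_j(\xi)$, $j\in\{-1,0,1\}$, be the orthogonal projection on the eigenspace of $K(\xi)$ for the
eigenvalue $j|\xi|$. Let $B=\Op(b)$, where either $b$ has degree $-1$, or $b=a\Pi_j$ with $a$ real, scalar and of degree $0$.
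In both cases $[K(\nabla),B]$ has order $0$. We use Calder\'on's commutator estimate
$\|[\varphi,B]\nabla\|_{\mathcal L(L^2)}\le C\|\varphi\|_{W^{1,\infty}}$ for scalar $\varphi$
\cite[Sections 3.6 and 4.1]{Taylor}. Together with \eqref{small} it gives
\[
\sup_t\|[P_{v_n}-P_0,B]\|_{\mathcal L(L^2)}\le C\delta_n .
\]
By \eqref{adj} and a Friedrichs regularization,
\[
\frac d{dt}\langle Bz_n,z_n\rangle=\big\langle(B_t+[P_{v_n},B]+BQ_{v_n}+R_{v_n}B)z_n,z_n\big\rangle .
\]
Integrating in time and using \eqref{small} again, we obtain
\begin{equation}\label{id}
\int_0^T\big\langle(B_t+[P_0,B]+BQ_0+R_0B)z_n,z_n\big\rangle\,dt\longrightarrow0 .
\end{equation}

First let $b$ have degree $-1$. The only term of order $0$ in \eqref{id} has the symbol $i\bar c\,[K(\xi),b]$.
Since $b$ is arbitrary, $\nu$ commutes with $K(\xi)$. Thus
\[
\nu=\sum_j\nu_j,\qquad\nu_j=\Pi_j\nu\Pi_j\ge0 .
\]
Put $m_j=\tr\nu_j$. The hypothesis $\chi_1Ez_n\to0$ gives $\sum_j\int\chi_1^2\tr(E^*E\,d\nu_j)=0$. As $E$ is injective on
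the range of each $\Pi_j$, we find
\begin{equation}\label{van}
m_j=0\quad\mbox{on }(0,T)\times B_{4r}\times\mathbb S^{d-1}.
\end{equation}

Next let $b=a\Pi_j$. The principal symbol of $[P_0,B]$ is
\[
(\bar u\cdot\nabla_xa)\Pi_j+\bar c\,K(\nabla_xa)\Pi_j
-\sum_i\partial_{\xi_i}(a\Pi_j)\big((\partial_i\bar u\cdot\xi)I+\partial_i\bar c\,K(\xi)\big).
\]
Differentiating $\Pi_j^2=\Pi_j$ and $K(\xi)\Pi_j=j|\xi|\Pi_j$ gives
\[
\Pi_k(\partial_{\xi_i}\Pi_j)\Pi_k=0\quad\mbox{for all }k,\qquad
\Pi_jK(\xi')\Pi_j=j\,\frac{\xi\cdot\xi'}{|\xi|}\,\Pi_j\quad\mbox{for all }\xi'\in\R^d .
\]
Since $\nu$ is block diagonal, the contribution of $B_t+[P_0,B]$ to \eqref{id} is therefore
$\int(a_t+\{H_j,a\})\,dm_j$, where $\{H_j,a\}=\nabla_\xi H_j\cdot\nabla_xa-\nabla_xH_j\cdot\nabla_\xi a$. The other two terms
involve only $\Pi_j\nu=\nu\Pi_j=\nu_j$. Hence
\begin{equation}\label{prop}
\Big|\int\big(a_t+\{H_j,a\}\big)\,dm_j\Big|\le C\int|a|\,dm_j ,
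\end{equation}
with $C$ independent of $a$.

Fix a ray of $H_j$. By Assumption \ref{rays}, it lies over $B_{4r}$ during some open interval $I\subset(0,T)$, and,
after shrinking $I$, so do all nearby rays. Choose a smooth $a_0\ge0$ of degree $0$ which is constant along the
rays of $H_j$, positive on the given ray, and supported on these nearby rays. Define a measure $\mathsf m$ on $(0,T)$ by
$\int\theta\,d\mathsf m=\int\theta(t)a_0\,dm_j$. Taking $a=\theta(t)a_0$ in \eqref{prop}, we get
\[
\Big|\int\theta'\,d\mathsf m\Big|\le C\int|\theta|\,d\mathsf m\qquad\forall\theta\in C_c^\infty(0,T).
\]
So $\mathsf m$ has a locally absolutely continuous density, whose derivative is bounded by $C$ times itself. This density
vanishes on $I$ by \eqref{van}, and hence on $(0,T)$ by Gronwall's lemma. Thus $m_j$ vanishes near every ray of $H_j$.
It follows that $\nu=0$, which proves Lemma \ref{high}. \hfill\rule{0.5em}{0.5em}

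\end{document}
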